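\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\U}{\mathcal{U}}
\newcommand{\PK}{\mathsf{PK}}
\newcommand{\J}{\mathsf{J}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cnf}{\mathrm{cnf}}
\newcommand{\loc}{\mathrm{loc}}

\title[Feasible Learning Needs Every Level]{Feasible Learning Needs Every Level:\\ Update Procedures, Bounded Depth Proofs and Bounded Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Update procedures describe the computational content of classical proofs as learning by levels. We prove that no level can be dispensed with when each learning step may inspect only a small part of the input.

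First, for every $d$ we construct contradictory $4$-CNFs of polynomial size for which $d+1$ levels find a false clause with $O(\log n)$ questions per step, while $d$ levels need $n^{\Omega(1)}$ questions per step.

Secondly, we deduce an exponential separation between any two consecutive depths of Frege proofs, by CNFs of constant width.

Last, we show that the $\forall\Sigma^b_1(\alpha)$ consequences of the relativized bounded arithmetic theories $T^d_2(\alpha)$ form a strict hierarchy.

The proofs rest on a jump operator for CNFs and on a switching lemma which undoes it.
\end{abstract}

\maketitle

\section{Introduction}

In his thesis \cite{Aschieri}, Aschieri explains classical proofs as programs that learn. The abstract form of such a program is the \emph{update procedure}, introduced by Avigad \cite{Avigad} and extended in \cite{Aschieri} to the transfinite. It examines the current guesses $f_1,\ldots,f_d$ for a sequence of Skolem functions, and either accepts them or corrects one value. A correction at level $i$ is justified by the lower levels, and remains justified as long as they do not change. The number $d$, called the \emph{ordinal} of the procedure, counts the Turing jumps being approximated.

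Are the levels really needed? If a procedure may be any term of G\"odel's system $\mathsf T$, one level already yields all the provably total functions of Peano Arithmetic \cite[Chapter 5]{Aschieri}. The levels have then been traded for the complexity of a single learning step. We show that, for procedures which access their input by questions, this trade cannot be avoided: removing one level may raise the cost of a step exponentially.

\medskip
\textit{The depth problem.} The question is a form of an old problem in proof complexity. Let $\PK_d$ be the sequent calculus for formulas of depth at most $d$, so that $\PK_0$ is resolution. Kraj\'\i\v{c}ek \cite{K94} separated consecutive depths exponentially, but by contradictions whose own depth grows with $d$; see also \cite{BB05}. For CNFs, the best separation known to us at all depths is the superpolynomial one obtained from Impagliazzo and Kraj\'\i\v{c}ek \cite{IK}, which is only quasipolynomial. The systems $\mathrm{Res}(k)$, which work with $k$-DNFs, were separated for constant $k$ in \cite{SBI}. To our knowledge it has remained open whether $\mathrm{Res}(\log)$ simulates all bounded depth proofs quasipolynomially on CNFs of small width; see \cite{ST,PT,K19}.

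\medskip
\textit{Witnesses in bounded arithmetic.} The uniform version of the problem concerns Buss's theories $T^d_2(\alpha)$, which have induction for $\Sigma^b_d$ formulas with an oracle $\alpha$ \cite{Buss}. It asks whether more induction proves the totality of more $\mathsf{NP}$ search problems, that is, more $\forall\Sigma^b_1(\alpha)$ sentences. Chiari and Kraj\'\i\v{c}ek \cite{CK} separated $T^1_2(\alpha)$ from $T^2_2(\alpha)$ in this sense. The search problems of the higher theories were characterized in \cite{KST,BB09,ST}, but we know of no separation among them.

\medskip
We answer the three questions together. The cost of a procedure bounds the number of questions asked in one step, and $\PK_d(k)$ is $\PK_d$ with decision trees of depth $k$ in place of literals. Precise definitions are in \S\ref{sec-prelim}.

\begin{theorem}[Hierarchy Theorem]\label{thm-main}
For every $d\geq1$ there are unsatisfiable CNFs $F_{d,n}$, of size polynomial in $n$ and with at most four literals per clause, such that the following hold. Here $\varepsilon=2^{-d}$, and the implied constants depend only on $d$.
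\begin{enumerate}
\item $F_{d,n}$ has an update procedure of ordinal $d+1$ and cost $O(\log n)$. Every update procedure of ordinal $d$ for it has cost $\Omega(n^\varepsilon)$.
\item If $d\geq2$, then $F_{d,n}$ has a $\PK_{d-1}$ refutation of polynomial size, while every $\PK_{d-2}$ refutation has size $2^{\Omega(n^\varepsilon)}$. More generally, every $\PK_{d-2}(k)$ refutation of size $S$ satisfies $k^2\log S=\Omega(n^\varepsilon)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Hierarchy of Provably Total Search Problems]\label{thm-ba}
For every $d\geq2$, some $\forall\Sigma^b_1(\alpha)$ sentence is provable in $T^{d+1}_2(\alpha)$ and not in $T^d_2(\alpha)$.
\end{theorem}

The proof of theorem \ref{thm-main} is self-contained. Theorem \ref{thm-ba} also uses the standard translation of bounded arithmetic into propositional logic.

\medskip
\textit{Sources of the ideas.} Replacing variables by small AND--OR circuits and then restricting at random is Kraj\'\i\v{c}ek's method \cite{K94}, which builds on H\aa stad's switching lemma \cite{Hastad}. Long chains of local reductions come from coloured polynomial local search \cite{KST} and game induction \cite{ST}. Hiding a value in a sum of random residues is the familiar XOR substitution, and relabelling every stage of a chain at random is Kilian's randomization \cite{Kilian}. Our switching argument identifies a term by satisfying it, as Razborov's does \cite{Razborov,Beame}. What is new is the jump operator of \S\ref{sec-jump}, together with the two symmetries that give a switching lemma for it with exponentially small error.

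\medskip
\textit{Plan of the paper.} In \S\ref{sec-prelim} we define update procedures and refutations, and extract the former from the latter. In \S\ref{sec-jump} we define the jump and show that one more level suffices to refute it. In \S\ref{sec-switch} we prove the switching lemma. In \S\ref{sec-hier} we use it to eliminate a level of learning and prove theorem \ref{thm-main}. In \S\ref{sec-ba} we prove theorem \ref{thm-ba}.

\section{Update Procedures and Refutations}\label{sec-prelim}

All our CNFs are nonempty, and every clause has between one and four literals, on distinct variables. A CNF is \emph{sparse} if each variable occurs in at most three clauses.

\subsection{Feasible Learning by Levels}

\begin{definition}[Update Procedures for a CNF]\label{def-up}
Let $R$ be an initial segment of $\mathbb N$ with at most $2^t$ elements. An \emph{update procedure of ordinal $d$ and cost $t$} for $F$ is a decision tree $\U$ of depth at most $t$ of the following kind. It asks for values of variables of $F$ and for values $f_i(x)$ of functions $f_1,\ldots,f_d:R\to R$, never repeating a question. Each leaf is labelled $\emptyset$ or $(i,x,m)$, with $1\leq i\leq d$ and $x,m\in R$. Writing $\U(\beta,f)$ for the label reached under an assignment $\beta$, we require:
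\begin{enumerate}
\item[(U1)] if $\U(\beta,f)=(i,x,m)$, $g_j=f_j$ for all $j<i$, and $g_i(x)=m$, then $\U(\beta,g)$ is not of the form $(i,x,m')$;
\item[(U2)] on every branch ending in $\emptyset$, the answers falsify a clause of $F$.
\end{enumerate}
\end{definition}

Condition (U1) is the defining condition of \cite[Chapter 6]{Aschieri}, for functions on a finite set. By the termination theorem proved there, for every $\beta$ the learning process generated by $\U$ reaches a zero, and (U2) says that a zero exhibits a false clause. The cost bounds a single step. We put no bound on the number of steps.

\subsection{Refutations as Strategies}

A \emph{test} is a Boolean function given by a decision tree. Tests are the formulas of \emph{level} $0$. A conjunction or disjunction of finitely many formulas has level one more than the greatest level of its members, and level $1$ if it has no members. Negation is defined by De Morgan's laws, exchanging the leaf labels of tests. The \emph{size} of a formula or proof is its number of symbols, each test counting as one.

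\begin{definition}[Refutations of Level $d$]
A \emph{refutation of level $d$} of $F$ is a finite directed acyclic graph whose nodes are labelled by \emph{positions}, which are finite sets of formulas of level at most $d$. There is one source, and its position is empty. A \emph{successor for $\varphi$} of a node with position $\Gamma$ is a successor whose position is contained in $\Gamma\cup\{\varphi\}$. Each node is of one of four kinds.
\begin{enumerate}
\item \emph{Cut}: for some $\varphi$, it has a successor for $\varphi$ and one for $\neg\varphi$.
\item \emph{$\wedge$-move}: for some $\bigwedge_m\varphi_m\in\Gamma$, it has a successor for one $\varphi_m$.
\item \emph{$\vee$-move}: for some $\bigvee_m\varphi_m\in\Gamma$, it has a successor for each $\varphi_m$.
\item \emph{Terminal}: $\Gamma$ contains a formula and its negation, or there is a clause of $F$ which is false under every assignment satisfying the tests in $\Gamma$.
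\end{enumerate}
The \emph{width} is the greatest number of formulas in a position. The refutation is \emph{plain} if all its tests are literals.
\end{definition}

We describe refutations as strategies of a Prover, as in \cite{Pudlak}. She \emph{wins} when all branches have ended. She \emph{obtains} $\varphi$ when all remaining branches have reached a position containing $\varphi$. Her usual way of obtaining $\varphi$ is to cut on it and win from $\neg\varphi$.

The lines of $\PK_d$ are \emph{cedents}: finite sets of formulas of level at most $d$, built from literals and read as disjunctions. The initial cedents are the clauses of $F$ and the sets $\{\varphi,\neg\varphi\}$. The rules are weakening, cut, and the introduction of $\bigwedge$ and $\bigvee$. A refutation is a dag-like derivation of the empty cedent. In $\PK_d(k)$ we allow tests of depth at most $k$, and every set of at most $k+1$ tests whose disjunction is a tautology is also initial. Thus $\PK_d(k)$ accommodates an extra bottom layer of connectives of fan-in $k$, and $\PK_0(k)$ simulates $\mathrm{Res}(k)$.

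The following comparison is of a standard kind; compare \cite{K94,BB05}.

\begin{proposition}[Strategies and Cedents]\label{prop-cedents}\
\begin{enumerate}
\item A $\PK_d(k)$ refutation of size $S$ yields a refutation of level $d+1$, size $S^{O(1)}$ and width $O(k)$, with tests of depth at most $k$.
\item A plain refutation of level $d+1$, size $S$ and width $w$ yields a $\PK_d$ refutation of size $S^{O(w)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Prover walks from the empty cedent towards the initial ones. At a cedent $\Delta$ she holds $\Delta^-=\bigwedge_{\varphi\in\Delta}\neg\varphi$. Each premise of $\Delta$ is contained in $\Delta\cup\{\varphi\}$ for a single side formula $\varphi$. By a cut, or by moves on the negated principal formula, she obtains $\neg\varphi$ for some premise $\Delta'$; for weakening nothing is needed. She then obtains $(\Delta')^-$, since its negation yields a member of $\Delta'$ whose negation she holds or can extract from $\Delta^-$. At an initial cedent she extracts the negations of all its members and wins.

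(2) An \emph{expansion} of a position replaces each conjunction of level $d+1$ by all its members, and each disjunction of level $d+1$ by one of its members. A position has at most $S^w$ expansions. Starting from the terminal nodes, we derive the cedent $\neg E=\{\neg\varphi:\varphi\in E\}$ for every expansion $E$.

At a terminal node, $\neg E$ is a weakening of an initial cedent. Cuts and moves on formulas of level at most $d$ correspond to rules of $\PK_d$. For a move on a formula of level $d+1$, the set $E$ already contains an expansion of a successor. For a cut on $\bigvee_m\varphi_m$ of level $d+1$, we have derived $\neg E\cup\{\neg\varphi_m\}$ for each $m$, and also $\neg E\cup\{\varphi_1,\varphi_2,\ldots\}$. Successive cuts give $\neg E$.
\end{proof}

The next theorem is the epsilon substitution method in a finite setting, with induction replaced by binary search.

\begin{theorem}[Extraction of Update Procedures]\label{thm-extract}
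If $F$ has a refutation of level $d$, size $S\geq2$ and width $w\geq1$, with tests of depth at most $k\geq1$, then $F$ has an update procedure of ordinal $d+1$ and cost $O(w(k+d)\log S)$.
\end{theorem}

\begin{proof}
Number the subformulas and their negations. Given $\beta$ and $f$, we define which of them are \emph{believed}. A test is believed if it is true under $\beta$. A disjunction $\varphi=\bigvee_m\varphi_m$ of level $i$ is believed if $f_i(\varphi)$ is the index $m$ of a believed member. A conjunction is believed if its negation is not. Deciding belief in a formula of level $i$ takes at most $k+d$ questions and involves only $\beta,f_1,\ldots,f_i$. A node is believed if all formulas in its position are.

Number the nodes $1,\ldots,s$ so that successors have greater numbers. Say that $1$ is \emph{reached}, that $s+1$ is not, and that $r$ with $1<r\leq s$ is reached if $f_{d+1}(r)$ is a believed node with number at least $r$. By binary search, $\U$ finds $r$ such that $r$ is reached and $r+1$ is not. This gives it a believed node $v\geq r$, which is the source if $r=1$. There are three cases.
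\begin{enumerate}
\item The node $v$ is terminal. No formula is believed together with its negation, so the answers received falsify a clause. Then $\U$ returns $\emptyset$.
\item The node $v$ is an $\wedge$-move from $\neg\varphi$ to $\neg\varphi_m$, where $\varphi$ has level $i$, and $\varphi_m$ is believed. Then $\U$ returns $(i,\varphi,m)$.
\item Otherwise $\U$ finds a believed successor $v'$ of $v$, by evaluating at most one more formula. It returns $(d+1,r+1,v')$.
\end{enumerate}
Condition (U2) is clear. For (U1), suppose that $g$ agrees with $f$ below the level of the returned update and incorporates that update. In case (2), $\varphi$ is believed under $g$, whereas an update at $\varphi$ is returned only when $\varphi$ is not believed. In case (3), $r+1$ is reached under $g$, whereas an update at $r+1$ is returned only when it is not reached.
\end{proof}

\subsection{Coding Finite Valued Variables}

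A \emph{system} consists of variables ranging over finite sets, and of \emph{constraints}, each forbidding one combination of values of at most four variables. We write equations and implications for the lists of combinations they forbid.

\begin{lemma}[Coding]\label{lem-code}
Every system $\mathcal S$ has a sparse CNF $\cnf(\mathcal S)$ of polynomial size with the following properties.
\begin{enumerate}
\item Each Boolean variable is interpreted as a function of one variable of $\mathcal S$, its \emph{source}. Under this interpretation, each clause is either always true or expresses a constraint on the sources of its variables.
\item There are literals $[x=v]$ such that Prover can \emph{ask for $x$}, obtaining $[x=v]$ for some $v$, and can win from the literals of any forbidden combination. Both strategies are plain, have polynomial size and use $O(1)$ additional literals at a time. For Boolean $x$, the literals $[x=0]$ and $[x=1]$ are complementary.
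\end{enumerate}
\end{lemma}

\begin{proof}
Keep the Boolean variables. For any other $x$, with values $v_1,\ldots,v_r$, introduce variables $[x=v_i]$, and variables $[x>i]$ for $0\leq i\leq r$ meaning that $x=v_j$ for some $j>i$. Add the clauses
\[
[x>0],\qquad \neg[x>r],\qquad \neg[x>i-1]\vee[x=v_i]\vee[x>i]\quad(1\leq i\leq r),
\]
and one clause for each constraint. Then give each occurrence of a Boolean variable its own copy, and join the copies of a variable by a cycle of implications. Each copy occurs in at most three clauses. We identify a variable with its first copy. Prover moves a literal between copies by following the cycle, forwards or backwards according to its sign. She asks for $x$ by following the displayed clauses.
\end{proof}

A partial assignment to $\mathcal S$ induces one to $\cnf(\mathcal S)$, and we do not distinguish the two. A conjunction of literals \emph{mentions} the sources of its variables.

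\section{The Jump of a CNF}\label{sec-jump}

\subsection{Idea of the Construction}

We give each literal a square Boolean array, and regard the literal as true when its array has an empty row, that is, a row of zeros. This is an $\exists\forall$ statement. The negated literal is treated in the same way, so truth values become the finite analogue of $\Delta^0_2$ facts.

A clause is enforced by a long chain. Along the chain, the arrays of its literals are repeatedly rotated among themselves and relabelled. At the end, the first array must have an empty row. Prover can trace this row back to one of the literals, and this lets her imitate a refutation of the original CNF at the price of one level.

For the lower bound we choose the relabellings at random and store the value of a literal in a single cell. If the cell contains $1$, its row looks like every other row. If it contains $0$, it looks like every other cell of its row. The choice of a true literal in a clause is stored in a single rotation, which looks like every other rotation. So whatever depends on the assignment is hidden, whichever value it takes.

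\subsection{Definition and Upper Bound}

Let $F$ be sparse. A \emph{gate} is a list of literals $\ell_0,\ldots,\ell_{w-1}$, indexed by $\Z_w$, with a \emph{target} $b\in\{0,1\}$. An assignment \emph{satisfies} the gate if one of the literals has value $b$. The gates of $F$ are its clauses, with target $1$, and for each variable $z$ the list $(z,\neg z)$, once with each target. Only the clauses can fail to be satisfied.

Let $N$ be the number of gates and put $M=N^7$. An \emph{array} is a family of Boolean variables indexed by $\Z_M^2$, the first coordinate being the row. Put
\[
P_0=\{(y,0):y\in\Z_M\},\qquad P_1=P_0\setminus\{(0,0)\}.
\]
The characteristic function of $P_b$ has an empty row exactly when $b=1$.

\begin{definition}[The Jump]\label{def-jump}
$\J(F)$ is the CNF of the following system. There is an array $X_\ell$ for every literal $\ell$. Every gate $G=(\ell_0,\ldots,\ell_{w-1};b)$ has its own arrays $X_{i,j}$, for $1\leq i\leq M$ and $j\in\Z_w$, and we write $X_{0,j}$ for $X_{\ell_j}$. It also has \emph{links} $1,\ldots,M$. Link $i$ consists of a \emph{rotation} $c_i\in\Z_w$ and of \emph{pointers} $u_{i,j,y},v_{i,j,y}\in\Z_M^2$, for $j\in\Z_w$ and $y\in\Z_M$. The constraints of $G$ are, for all values of the indices,
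\begin{align*}
c_i=c\ \wedge\ u_{i,j,y}=(y',s)\ &\rightarrow\ X_{i-1,j+c}(y,a)=X_{i,j}(y',a+s),\\
c_i=c\ \wedge\ v_{i,j,y}=(y',s)\ &\rightarrow\ X_{i,j}(y,a)=X_{i-1,j+c}(y',a+s),
\end{align*}
together with the \emph{end constraints}, which say cell by cell that $X_{M,0}$ is the characteristic function of $P_b$.
\end{definition}

The CNF $\J(F)$ is again sparse, and its size is polynomial in that of $F$.

\begin{theorem}[One More Level Suffices]\label{thm-upper}
Let $d\geq1$. If $F$ has a plain refutation of level $d$, size $S$ and width $w$, then $\J(F)$ has a plain refutation of level $d+1$, size $(SN)^{O(1)}$ and width $w+O(1)$.
\end{theorem}

\begin{proof}
For an array $A$, put $E(A,y)=\bigwedge_a\neg A(y,a)$. A \emph{witness} for $\ell$ is a formula $E(X_\ell,y)$.

Prover can carry an empty row across a link. Suppose she holds $E(X_{i,j},y)$. She asks for $c_i$ and $v_{i,j,y}$, receives $c$ and $(y',s)$, and obtains $E(X_{i-1,j+c},y')$. Indeed, the negation of this formula yields a true cell $X_{i-1,j+c}(y',a')$, which violates a constraint together with $\neg X_{i,j}(y,a'-s)$. The pointers $u$ serve in the same way in the forward direction. This gives two strategies.

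\smallskip
(A) \emph{For any gate with target $1$, Prover obtains a witness for one of its literals.} She obtains $E(X_{M,0},0)$ from the end constraints and carries it backwards.

\smallskip
(B) \emph{From witnesses for $z$ and $\neg z$, Prover wins.} She carries both forwards through the gate $(z,\neg z;0)$, always holding an empty row of each of its two current arrays. At the end she holds some $E(X_{M,0},y)$, against the end constraint $X_{M,0}(y,0)=1$.

\smallskip
We now translate formulas. For a disjunction $D$ of literals, let $D^*$ be the disjunction of all witnesses for its members, and let $(\neg D)^*=\neg D^*$. For a variable $z$, let $z^*$ be the disjunction of all witnesses for $z$, and let $(\neg z)^*=\neg z^*$. Above level $1$, the translation commutes with the connectives. It commutes with negation, and formulas of level at most $d$ become formulas of level at most $d+1$.

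\smallskip
(C) \emph{From $D^*$ Prover obtains a witness for some member of $D$. From $\neg D^*$ she obtains a witness for $\neg\ell$, for any member $\ell$ that she chooses.} The first claim is a $\vee$-move. For the second she applies (A) to the gate with target $1$ that lists $\ell$ and $\neg\ell$. If she receives a witness for $\ell$, an $\wedge$-move on $\neg D^*$ yields its negation and she wins. The same arguments show that from $\ell^*$ she obtains a witness for $\ell$.

\smallskip
(D) \emph{From a witness for $\ell$ Prover obtains $\ell^*$.} She cuts on $\ell^*$ and wins from $(\neg\ell)^*$ by (C) and (B).

\smallskip
Replace every position $\Gamma$ of the given refutation by $\Gamma^*$. Cuts, moves above level $1$ and complementary pairs are preserved. Moves at level $1$ are simulated by (C) and (D). If the literals in $\Gamma$ falsify a clause, Prover obtains a witness for some literal $\ell$ of the clause by (A), obtains one for $\neg\ell$ by (C), and wins by (B).

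Each of these strategies holds $O(1)$ additional formulas at a time, drawn from a set of polynomial size. Sharing the nodes which have the same position and the same stage of the strategy gives the stated bounds.
\end{proof}

\section{A Switching Lemma for the Jump}\label{sec-switch}

Throughout this section $F$ is sparse and $\beta$ ranges over total assignments to its variables.

\subsection{Random Restrictions}

Let $\Lambda$ be the group of permutations of $\Z_M^2$ of the form $(y,a)\mapsto(\pi(y),a+s(y))$, where $\pi$ permutes $\Z_M$ and $s:\Z_M\to\Z_M$. We use two cyclic subgroups of order $M$. The group $H_0$ consists of the maps $(y,a)\mapsto(y+e,a)$. The group $H_1$ consists of the maps that shift row $0$ and fix all other rows pointwise. For $b=0,1$,
\begin{equation}\label{eq-H}
\text{$H_b$ preserves $P_b$, and the $H_b$-orbit of $(0,0)$ has $M$ elements.}
\end{equation}

\begin{definition}[Restrictions]
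A \emph{restriction} $\rho$ consists of the following independent, uniformly random choices.
\begin{enumerate}
\item For every array $A$, an element $\gamma_A\in\Lambda$. For the array $X_{M,0}$ of a gate with target $b$, it is chosen in $H_b$.
\item For every gate $G$ with $w$ literals, a link $p_G\in\{1,\ldots,M\}$, and a vector $(r_1,\ldots,r_M)\in\Z_w^M$ with sum $0$.
\end{enumerate}
The \emph{pin} of $A$ is the variable $A(\gamma_A(0,0))$.

For every $\beta$ we define a partial assignment $\rho[\beta]$ to the system of definition \ref{def-jump}. Consider a gate $G$, and write $p$ for $p_G$ and $\gamma_{i,j}$ for $\gamma_{X_{i,j}}$.
\begin{enumerate}
\item[(a)] For $i\neq p$, put $c_i=r_i$. If $\beta$ satisfies $G$, put $c_p=r_p+s$, where $\ell_s$ is the first literal of $G$ with the target value. Otherwise $c_p$ is undefined.
\item[(b)] If $c_i$ is defined, let $\delta=\gamma_{i,j}\circ\gamma_{i-1,j+c_i}^{-1}$ and put $u_{i,j,y}=\delta(y,0)$ and $v_{i,j,y}=\delta^{-1}(y,0)$. Otherwise the pointers of link $i$ are undefined.
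\item[(c)] The array $X_\ell$ \emph{carries} $\ell$. The array $X_{i,j}$ carries $\ell_{j+c_1+\cdots+c_i}$ if $c_1,\ldots,c_i$ are defined, and carries nothing otherwise.
\item[(d)] Apart from its pin, every array $A$ agrees with the characteristic function of $\gamma_A(P_1)$. The pin has value $1-\beta(\ell)$ if $A$ carries $\ell$, and is undefined if $A$ carries nothing.
\end{enumerate}
\end{definition}

So an array $A$ which carries $\ell$ is the characteristic function of $\gamma_A(P_{\beta(\ell)})$. We say that $G$ \emph{owns} the variables of link $p_G$ and the pins of its arrays $X_{i,j}$ with $i\geq1$. The pins of $X_z$ and $X_{\neg z}$ are owned by the gate $(z,\neg z;0)$.

\begin{lemma}[Locality and Soundness]\label{lem-local}\
\begin{enumerate}
\item A variable without an owner is defined in $\rho[\beta]$, with a value independent of $\beta$. For a variable owned by $G$, both its value and whether it is defined depend only on the values of $\beta$ on the variables of $G$. It is undefined only if $G$ is a clause of $F$ falsified by $\beta$.
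\item $\rho[\beta]$ falsifies no clause of $\J(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is immediate from the definition. For (2), we check the constraints whose variables are all defined.

If $c_i$ is defined, then $X_{i-1,j+c_i}$ and $X_{i,j}$ carry the same literal, or both carry nothing. The map $\delta$ sends the cell $\gamma_{i-1,j+c_i}(q)$ to the cell $\gamma_{i,j}(q)$ for every $q$. So it matches pin with pin, and the other cells with cells of equal value. Moreover $\delta(y,a)=\delta(y,0)+(0,a)$, and likewise for $\delta^{-1}$. Hence the constraints of link $i$ hold.

If $G$ is satisfied, then $c_1+\cdots+c_M=s$. So $X_{M,0}$ carries a literal with the target value $b$, and equals the characteristic function of $\gamma_{M,0}(P_b)=P_b$. If $G$ is not satisfied, then $b=1$, and $X_{M,0}$ agrees with the characteristic function of $P_1$ except at its undefined pin.
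\end{proof}

\subsection{Two Symmetries}

An \emph{item} is a gate or a literal of $F$. The \emph{location} $\loc_\beta(h,\rho)$ of an item $h$ is a set of variables. For a gate, it consists of the variables of link $p_h$. For a literal, it consists of the pins of the arrays which carry $h$ in $\rho[\beta]$.

Let $B$ be a nonempty set of assignments. A gate is \emph{steady in $B$} if the members of $B$ agree on its variables and satisfy it. A literal is \emph{steady in $B$} if the members of $B$ agree on the variables of all gates containing it.

\begin{lemma}[Hiding]\label{lem-hide}
Let $h$ be steady in $B$. There is an action $\rho\mapsto\rho^e$ of $\Z_M$ on restrictions, preserving their distribution, such that for all $\beta\in B$:
\begin{enumerate}
\item $\rho^e[\beta]=\rho[\beta]$ for all $e$;
\item $\loc_\beta(h',\rho^e)=\loc_\beta(h',\rho)$ for all $e$ and all items $h'\neq h$;
\item the $M$ sets $\loc_\beta(h,\rho^e)$ are pairwise disjoint.
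\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Case 1: $h$ is a gate.} The index $s$ in (a) is the same for all $\beta\in B$. Replace $p=p_h$ by $p'=p+e$ modulo $M$, add $s$ to $r_p$, and subtract $s$ from $r_{p'}$. This is an action by bijections, and the sum of the $r_i$ remains $0$.

For $\beta\in B$, the vector $(c_1,\ldots,c_M)$ does not change. Neither do the elements $\gamma_A$. Hence the pointers, the pins, the carried literals and the values of all cells are unchanged, which gives (1) and (2). Different links have no variable in common, which gives (3).

\emph{Case 2: $h$ is a literal $\ell$.} The value $b=\beta(\ell)$ is the same for all $\beta\in B$. So is the set $\mathcal A$ of arrays carrying $\ell$, and this set does not depend on the elements $\gamma_A$. Fix an isomorphism $e\mapsto\eta_e$ from $\Z_M$ to $H_b$. Replace $\gamma_A$ by $\gamma_A\circ\eta_e$ for every $A\in\mathcal A$.

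If an array $X_{M,0}$ belongs to $\mathcal A$, then its gate has target $b$, so its element stays in $H_b$. The distribution is therefore preserved.

By \eqref{eq-H}, each $A\in\mathcal A$ is still the characteristic function of $\gamma_A(P_b)$. A defined link joins an array of $\mathcal A$ only to another array of $\mathcal A$, and then $\eta_e$ cancels in $\delta$. This gives (1). Only the pins of arrays in $\mathcal A$ move, which gives (2). By \eqref{eq-H}, each of these pins visits $M$ different cells, which gives (3).
\end{proof}

\subsection{The Canonical Tree}

Call two variables of $F$ \emph{adjacent} if they occur in a common gate. A variable lies in at most five gates and is adjacent to at most nine other variables. So fewer than $100$ variables lie within distance $2$ of it.

A \emph{term} is a conjunction of literals of $\J(F)$. Given $\rho$, it \emph{holds at $\beta$} if $\rho[\beta]$ defines all its variables and makes it true.

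\begin{definition}[Canonical Tree]
Let $D$ be an ordered list of terms. The tree $T(D,\rho)$ asks for variables of $F$ in rounds. Let $\theta_{j-1}$ be the partial assignment formed by the answers received before round $j$. In round $j$:
\begin{enumerate}
\item Let $\tau_j$ be the first term of $D$ which holds at some extension of $\theta_{j-1}$. If there is none, stop with the label \emph{none}.
\item Let $\mathcal G_j$ be the set of gates which own a variable mentioned by $\tau_j$ and contain a variable not assigned by $\theta_{j-1}$. If $\mathcal G_j$ is empty, stop with the label $\tau_j$.
\item Let $K_j$ be the set of unassigned variables of the gates in $\mathcal G_j$. Ask for all unassigned variables within distance $2$ of $K_j$, including those of $K_j$.
\end{enumerate}
\end{definition}

By lemma \ref{lem-local}, on input $\beta$ the tree returns a term which holds at $\beta$, or returns \emph{none} if no term of $D$ holds at $\beta$.

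\begin{theorem}[Switching Lemma]\label{thm-switch}
There is an absolute constant $N_0$ with the following property. If $N\geq N_0$ and every term of $D$ has at most $N$ literals, then for every integer $g\geq1$
\[
\Pr_\rho\bigl[\,T(D,\rho)\text{ has depth greater than }400g\,\bigr]\ \leq\ 2\cdot4^{-g}.
\]
\end{theorem}

\begin{proof}
We attach a short \emph{plan} to every long branch, and show that each plan arises with very small probability.

\smallskip
\emph{Step 1: the plan of a branch.} Fix $\rho$ and a branch with more than $400g$ questions. Let $1,\ldots,T$ be its rounds which ask questions, and let $m=\sum_{j\leq T}|\mathcal G_j|$. The sets $\mathcal G_j$ are pairwise disjoint, and so are the sets $K_j$. Round $j$ asks at most $400|\mathcal G_j|$ questions, so $m>g$.

For each $j$, choose an assignment $\sigma_j$ to $K_j$ such that $\tau_j$ holds at every extension of $\theta_{j-1}\cup\sigma_j$. It exists by the choice of $\tau_j$ and lemma \ref{lem-local}. Define total assignments $\beta_1,\ldots,\beta_T$ by
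\[
\beta_j(z)=\begin{cases}
\sigma_i(z)&\text{if $z\in K_i$ for some $i\geq j$,}\\
\theta_T(z)&\text{otherwise, if $\theta_T$ assigns $z$,}\\
0&\text{otherwise.}
\end{cases}
\]
They have two properties.

\begin{enumerate}
\item[(i)] \emph{$\tau_j$ is the first term of $D$ which holds at $\beta_j$.} Indeed, $\beta_j$ extends $\theta_{j-1}\cup\sigma_j$, and no earlier term holds at any extension of $\theta_{j-1}$.
\item[(ii)] \emph{$\beta_1,\ldots,\beta_j$ agree on every variable $z'$ within distance $2$ of $K_j$.} They can disagree on $z'$ only if $z'\in K_i$ for some $i<j$. But then a variable of $K_j$ would have been assigned by the end of round $i$, which is impossible.
\end{enumerate}

Each gate $G\in\mathcal G_j$ now \emph{names} an item. Choose a variable owned by $G$ and mentioned by $\tau_j$. By (i), it is defined in $\rho[\beta_j]$. If it belongs to link $p_G$, then $\beta_j$ satisfies $G$, and $G$ names itself. Otherwise it is the pin of an array carrying a literal of $G$, and $G$ names that literal. In both cases $\tau_j$ mentions a variable in the location of the item under $\beta_j$.

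The named item is steady in $\{\beta_1,\ldots,\beta_j\}$. This follows from (ii): the gate $G$ contains a variable of $K_j$, so every gate sharing a literal with $G$ has all its variables within distance $2$ of $K_j$.

The \emph{plan} of the branch records the sets $\mathcal G_j$, the assignments $\sigma_j$, the answers received and the named items. The sets $\mathcal G_j$ determine the sets $K_j$ and the questions asked. Hence a plan is specified by a list of $m$ gates and $O(1)$ further bits for each. There are at most $(CN)^m$ plans with $m$ gates, for an absolute constant $C$.

\smallskip
\emph{Step 2: the probability of a plan.} Fix a plan with $m$ gates which arises from some restriction. It determines $\beta_1,\ldots,\beta_T$, which from now on do not depend on $\rho$. An item is named by at most five gates, so the plan names $q\geq m/5$ distinct items. List them as $h_1,\ldots,h_q$, with rounds $j_1\leq\cdots\leq j_q$ in which they are named.

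Let $\mathcal E_l$ be the event that some term of $D$ holds at $\beta_{j_l}$, and that the first such term mentions a variable of $\loc_{\beta_{j_l}}(h_l,\rho)$. By Step 1, every restriction which gives rise to the plan lies in $\mathcal E_1\cap\cdots\cap\mathcal E_q$.

Apply lemma \ref{lem-hide} to $h_l$ and $B=\{\beta_1,\ldots,\beta_{j_l}\}$. By parts (1) and (2) of the lemma, the events $\mathcal E_1,\ldots,\mathcal E_{l-1}$ are invariant under the action. By part (1), the first term which holds at $\beta_{j_l}$, if there is one, is the same for all the restrictions $\rho^e$. It mentions at most $N$ variables. By part (3), therefore, at most $N$ of the $M$ restrictions $\rho^e$ lie in $\mathcal E_l$. Averaging over $e$ gives
\[
\Pr[\mathcal E_1\cap\cdots\cap\mathcal E_l]\ \leq\ \frac NM\,\Pr[\mathcal E_1\cap\cdots\cap\mathcal E_{l-1}].
\]
So the plan arises with probability at most $(N/M)^q\leq N^{-6m/5}$.

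\smallskip
\emph{Step 3: summation.} If $N\geq(4C)^5$, the probability of a long branch is at most
\[
\sum_{m>g}(CN)^mN^{-6m/5}\ \leq\ \sum_{m>g}4^{-m}\ \leq\ 2\cdot4^{-g}.\qedhere
\]
\end{proof}

\section{The Hierarchy of Learning}\label{sec-hier}

\subsection{Elimination of the First Level}

At level $1$, the existence of a justified value for $f_1(x)$ is a DNF in the input. After a restriction, a shallow tree finds such a value whenever there is one, and nothing is left to learn at that level.

\begin{theorem}[Elimination of a Level]\label{thm-elim}
Let $F$ be sparse and unsatisfiable, with $N\geq N_0$ gates. Let $d\geq1$ and $t\geq2$. If $\J(F)$ has an update procedure of ordinal $d+1$ and cost $t$, then $F$ has one of ordinal $d$ and cost $400t^2$.
\end{theorem}

\begin{proof}
If $t>N$, ask for all variables of $F$ and return $\emptyset$. So assume $t\leq N$, and let $\U$ be the given procedure.

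For $x\in R$, form a list $D_x$ with one term for each branch of $\U$ ending in a label $(1,x,m)$. The term consists of the answers about variables of $\J(F)$ on that branch, and we tag it with $m$. There are at most $2^t$ lists, and $2^t\cdot2\cdot4^{-t}<1$. By theorem \ref{thm-switch} we can fix $\rho$ such that every $T(D_x,\rho)$ has depth at most $400t$.

Let $h_\beta(x)$ be the tag of the term returned by $T(D_x,\rho)$ on input $\beta$, and let $h_\beta(x)=0$ if it returns \emph{none}. Let $\hat\beta$ be a fixed total extension of $\rho[\beta]$.

The new procedure $\U'(\beta,f_1,\ldots,f_d)$ simulates $\U(\hat\beta,h_\beta,f_1,\ldots,f_d)$. It computes values of $h_\beta$ by the canonical trees. To evaluate a variable of $\J(F)$ whose source has an owner, it asks for the variables of that gate. If the variable turns out to be undefined in $\rho[\beta]$, it stops and returns $\emptyset$. By lemma \ref{lem-local}(1), its answers then falsify a clause of $F$.

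Suppose that the simulation ends without meeting an undefined variable. Its result is not $\emptyset$, by (U2) and lemma \ref{lem-local}(2).

Nor is its result of the form $(1,x,m)$. Otherwise the branch just followed gives a term of $D_x$ which holds at $\beta$. So $T(D_x,\rho)$ returns a term which holds at $\beta$, with tag $m'=h_\beta(x)$. Choose functions $f'$ agreeing with the answers on the branch of $\U$ from which this term comes. Then $\U(\hat\beta,f')=(1,x,m')$. Since $h_\beta(x)=m'$, condition (U1) forbids the result $(1,x,m)$.

Hence the result is $(i,x,m)$ with $i\geq2$, and $\U'$ returns $(i-1,x,m)$. For fixed $\beta$, both $\hat\beta$ and $h_\beta$ are fixed, so $\U'$ inherits (U1) from $\U$. Each question of $\U$ is replaced by at most $400t$ questions.
\end{proof}

\subsection{The Base Case}

We start from the least element principle. The system $\mathcal O_n$ has Boolean variables $e_{xy}$ for distinct $x,y\in\{1,\ldots,n\}$, read as ``$x$ is below $y$''. It also has variables $m_x\in\{1,\ldots,n\}\setminus\{x\}$. Its constraints are, for distinct $x,y,z$,
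\[
e_{xy}\neq e_{yx},\qquad e_{xy}\wedge e_{yz}\rightarrow e_{xz},\qquad m_x=y\rightarrow e_{yx}.
\]
Both halves of the next lemma are familiar in other formulations; see \cite{Stalmarck} and \cite{CK,BG}.

\begin{lemma}[Least Element Principle]\label{lem-base}\
\begin{enumerate}
\item $\cnf(\mathcal O_n)$ has a plain refutation of level $1$, polynomial size and width $O(1)$.
\item If it has an update procedure of ordinal $1$ and cost $t\geq1$, then $2t(t+1)>n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Prover holds a formula $L(x,i)=\bigwedge_{y\leq i,\,y\neq x}e_{xy}$ with $x\leq i$, beginning with $L(1,1)$. She cuts on $e_{x,i+1}$. If it is true, she obtains $L(x,i+1)$. If it is false, she obtains $e_{i+1,x}$, and then $L(i+1,i+1)$ by transitivity. From $L(x,n)$ she asks for $m_x$ and wins.

(2) Suppose $2t(t+1)\leq n$. A \emph{state} is a linear order on a subset $V$ of $\{1,\ldots,n\}$, together with a partial map sending elements of $V$ to smaller elements of $V$. It defines $e_{xy}$ for $x,y\in V$, and $m_x$ on the domain of the map. It violates no constraint. Any further variable can be defined by adding at most two elements, a new value of $m_x$ being a fresh element placed at the bottom.

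We run the procedure against a growing state, initially empty. A question about a Boolean variable is answered by extending the state to define its source. For a question $f_1(x)$, we look for a branch ending in a label $(1,x,m)$ whose Boolean answers all hold in some extension of the current state. If there is one, we pass to such an extension and answer $m$. This needs at most $2t$ new elements, since we may discard those not involved in the branch. If there is none, we answer $0$. If the run ends in $(1,x,m)$ and $f_1(x)$ was not asked, we treat $f_1(x)$ as one more question. At most $2t(t+1)$ elements are used, so fresh ones are always available.

The run cannot end in $\emptyset$, since a state falsifies no clause. So it ends in some $(1,x,m)$. The Boolean answers of this very branch hold in the final state. Hence the search made for $f_1(x)$ succeeded, giving a branch with label $(1,x,m')$ and the answer $m'$.

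Extend the final state to an assignment $\beta$, and our answers about $f_1$ to a function $g$. Then $\U(\beta,f)=(1,x,m')$ for some $f$, while $g(x)=m'$ and $\U(\beta,g)=(1,x,m)$. This contradicts (U1).
\end{proof}

\subsection{Proof of the Hierarchy Theorem}

Define
\[
F_{1,n}=\cnf(\mathcal O_n),\qquad F_{d+1,n}=\J(F_{d,n}).
\]
Fix $d$ and let $n$ be large. These CNFs are sparse and have size polynomial in $n$. By lemma \ref{lem-base}(1) and theorem \ref{thm-upper},
\begin{equation}\label{eq-upper}
\text{$F_{d,n}$ has a plain refutation of level $d$, polynomial size and width $O(1)$.}
\end{equation}
In particular it is unsatisfiable. The upper bound in theorem \ref{thm-main}(1) follows from theorem \ref{thm-extract}, and the one in (2) from proposition \ref{prop-cedents}(2).

Suppose that $F_{d,n}$ has an update procedure of ordinal $d$ and cost $t\geq2$. Applying theorem \ref{thm-elim} $d-1$ times, we get a procedure of ordinal $1$ for $F_{1,n}$, of cost at most $(400t)^{2^{d-1}}$. By lemma \ref{lem-base}(2), this cost is $\Omega(\sqrt n)$. Hence $t=\Omega(n^{2^{-d}})$, which proves (1).

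Finally, let $d\geq2$ and take a $\PK_{d-2}(k)$ refutation of $F_{d,n}$ of size $S$. By proposition \ref{prop-cedents}(1) and theorem \ref{thm-extract}, it yields an update procedure of ordinal $d$ and cost $O(k^2\log S)$. By (1), $k^2\log S=\Omega(n^{2^{-d}})$. Taking $k=1$ gives the bound for $\PK_{d-2}$. \qed

\section{Provably Total Search Problems}\label{sec-ba}

A $\forall\Sigma^b_1(\alpha)$ sentence asserts that for every $x$ there is a witness, of length polynomial in $\log x$, which passes a polynomial time check with oracle $\alpha$. For fixed $x$, its negation is a CNF in the bits of $\alpha$, with a clause denying each accepting computation of the check. These clauses have polylogarithmic width. We allow them as initial cedents in the following form of the Paris--Wilkie translation \cite{PW}. See \cite{K01} for $d=2$, and \cite{BB05,ST} in general.

\begin{theorem}[Propositional Translation]\label{thm-pw}
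Let $d\geq2$. If $T^d_2(\alpha)$ proves a $\forall\Sigma^b_1(\alpha)$ sentence, then the CNFs expressing its negation at $x$ have $\PK_{d-2}(k)$ refutations of size $S$, with $k$ and $\log S$ polynomial in $\log x$.
\end{theorem}

\begin{proof}[Proof of theorem \ref{thm-ba}]
Let $w$ bound the width of the refutations in \eqref{eq-upper}. Let $\alpha$ code three objects of size at most $x$: a CNF with at most four literals per clause, an assignment, and a purported plain refutation of level $d$ and width $w$. The nodes are numbered so that successors have greater numbers. The code provides pointers to immediate subformulas, negations and successors, and to the clause or complementary pair at each terminal node.

Let $\mathrm{Ref}_d$ say that, for every $x$, either one of the local conditions defining a refutation fails or some clause is false under the assignment. This is a $\forall\Sigma^b_1(\alpha)$ sentence.

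We prove $\mathrm{Ref}_d$ in $T^{d+1}_2(\alpha)$. Assume that all local conditions hold and all clauses are true. Truth of a formula of level at most $d$ is a Boolean combination of $\Sigma^b_d(\alpha)$ conditions. So the statement
\[
\text{``some node with number at least $r$ has a position consisting of true formulas''}
\]
is $\Sigma^b_{d+1}(\alpha)$. It holds at the source. It passes from $r$ to $r+1$, because a true position is not terminal and has a true successor. Induction on $r$ gives a node beyond the last one, a contradiction.

Suppose that $T^d_2(\alpha)$ proved $\mathrm{Ref}_d$. In the refutations given by theorem \ref{thm-pw}, fix the bits of $\alpha$ which code the CNF and the refutation, so that they describe $F_{d,n}$ and its refutation \eqref{eq-upper}. Here $x$ is polynomial in $n$. Each initial clause then becomes true or becomes a weakening of a clause of $F_{d,n}$. We obtain $\PK_{d-2}(k)$ refutations of $F_{d,n}$ with $k^2\log S$ polynomial in $\log n$, against theorem \ref{thm-main}(2).
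\end{proof}

With the case $d=1$ of \cite{CK}, every step of the hierarchy is thus strict. In particular, $T_2(\alpha)=\bigcup_dT^d_2(\alpha)$ is not $\forall\Sigma^b_1(\alpha)$-conservative over any $T^d_2(\alpha)$.

\section{Conclusions and Further Work}

In the infinite setting of \cite{Aschieri}, each level of an update procedure approximates one Turing jump. The operator $\J$ plays the same role for finite problems: one more level of reasoning suffices to refute $\J(F)$, and one level of learning can be removed in passing back to $F$. So the ordinal of an update procedure measures a resource even when the problem to be solved is only that of finding a false clause.

Our separations are relative to an oracle, and they do not separate the unrelativized theories $T^d_2$. Also, each jump increases the size polynomially, so the bounds deteriorate quickly with $d$. It would be interesting to find a more economical jump, which could handle a number of levels growing with the input. Another open question is whether a similar operator separates the depths of Frege systems with counting connectives.

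\end{document}
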